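\documentclass[12pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\df}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sp}{\mathrm{S}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\MU}{\mathrm{MU}}
\DeclareMathOperator{\csph}{csph}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\mcp}{MacP}

\begin{document}

\begin{center}
{\Large Smooth resolutions of combinatorial differential manifolds}
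\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every closed oriented combinatorial differential manifold is the degree one image of a smooth manifold, with no hypothesis on its dimension or its oriented matroids. We also show that some PL manifolds are not homotopy equivalent to any combinatorial differential manifold.
\end{abstract}

\section{Introduction}

\subsection{Motivation and History}

A smooth triangulation of a manifold flattens the star of each simplex into a tangent space. Gelfand and MacPherson showed that the oriented matroids of these flattenings retain enough information to compute rational Pontrjagin classes \cite{GM}; see \cite{AA} for a detailed account. MacPherson then dropped the smooth structure and kept only the oriented matroids \cite{Mac}. The result is a combinatorial differential manifold, or CD manifold. Its oriented matroids need not be realizable, and nothing in the definition suggests that it comes from anything smooth. The basic question is how close to smooth it must be.

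This question is a main source of the MacPhersonian conjecture \cite{MZ,AndMB}. A CD manifold has a tangent matroid bundle, and matroid bundles are classified by the MacPhersonian $\mcp_{k,\infty}$. If the natural map from the Grassmannian to the MacPhersonian were a homotopy equivalence, then this bundle would be a vector bundle. The conjectured homotopy types were established by Babson in rank 2 \cite{Bab} and by Dobbins in rank 3 \cite{Dob}. A proof for all ranks was withdrawn \cite{Biss}, and related statements about oriented matroids of higher rank have turned out to be false \cite{Liu,GK}. However, PL manifolds of dimension at most 7 are smoothable, so the question about CD manifolds only becomes serious in ranks far beyond 3.

Two general results are closest to ours. Anderson proved that a CD manifold whose oriented matroids are all Euclidean is a PL manifold \cite{AndCD}. Anderson and Davis attached a spherical fibration to every matroid bundle, and used it to define Stiefel--Whitney and Euler classes \cite{AD}. These features are shared by all PL manifolds. We know of no earlier result that separates CD manifolds from PL manifolds.

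Here we give one. Thom showed that not every homology class is represented by a smooth manifold \cite{Thom}, and this can happen even for the fundamental class of a PL manifold \cite[Section IV.7]{Rud}. We prove that it never happens for a CD manifold. This falls short of showing that CD manifolds are smoothable, and it does not decide the MacPhersonian conjecture in any new rank. It is independent of that conjecture and holds in every dimension.

\subsection{Main theorem}

As in \cite{GM,AA}, the underlying space of a CD manifold is assumed here to be a closed manifold; see Definition \ref{defCD}. We write $\MSO$ and $\MU$ for oriented and complex smooth bordism.

\begin{theorem}
\label{thmMain}
Every oriented CD manifold $X$ of dimension $n$ receives a degree one map from a closed oriented smooth $n$-manifold. Moreover, $X$ satisfies Poincar\'e duality in smooth bordism: $\MSO^i(X)\cong\MSO_{n-i}(X)$.
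\end{theorem}

Smooth manifolds carry CD structures \cite{Mac}, so Steenrod's problem has the same answer in both categories.

\begin{corollary}
An integral homology class of a space is represented by an oriented CD manifold if and only if it is represented by a closed oriented smooth manifold.
\end{corollary}

\begin{theorem}
\label{thmPL}
In every sufficiently large dimension there is a closed oriented PL manifold that is not homotopy equivalent to any CD manifold. In particular, none of its triangulations has a CD structure.
\end{theorem}

Both theorems come from the next two. The first says that the tangent matroid bundle really is tangent to the manifold.

\begin{theorem}
\label{thmTangent}
The spherical fibration of the tangent matroid bundle of a CD manifold $X$ is fiber homotopy equivalent to the tangent spherical fibration of $X$. Hence, the combinatorial Stiefel--Whitney and Euler classes of \cite{AD} are those of $X$.
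\end{theorem}

\begin{theorem}
\label{thmThom}
If the spherical fibration of a matroid bundle over a finite poset is orientable, then it has a Thom class in $\MSO$.
\end{theorem}

\subsection{Outline}

Section \ref{secTools} contains two tools. In Section \ref{secMain} we deduce Theorems \ref{thmMain} and \ref{thmPL} from Theorems \ref{thmTangent} and \ref{thmThom}.

In Section \ref{secCone} we prove Theorem \ref{thmThom} by complexifying an arbitrary oriented matroid. We associate to it a cone in $\C^E$ that is invariant under complex scalars, is monotone under weak maps, and has the homotopy type of a complex vector space near the origin. The idea of obtaining a circle action from rank 2 data goes back to \cite{GM,Bab}, and our cone is related to the tope-pair model of Delucchi and Falk \cite{DF}.

In Section \ref{secTangent} we prove Theorem \ref{thmTangent} by regarding a covector as a piecewise linear function on a star and pairing it with the directions in which it increases. The main point is that these directions form a contractible set, even for non-Euclidean oriented matroids. In both sections we state the key lemma, use it, and then prove it.

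\subsection{Oriented matroids and covectors}

Our reference is \cite{BLSWZ}. Sign vectors are ordered coordinatewise by $0<+$ and $0<-$. For an oriented matroid $\M$ of rank $k$ on $E$, let $\csph(\M)$ be the poset of nonzero covectors. For oriented matroids of the same rank, $\M'\le\M$ in the \df{weak order} when each covector of $\M'$ is below a covector of $\M$. Equivalently, a chirotope of $\M'$ is obtained from one of $\M$ by replacing some values by $0$. Oriented matroids of rank or corank at most 2 are realizable. We use two further facts.

\begin{enumerate}
\item[(O1)] The order complex $\|\csph(\M)\|$ is a $(k-1)$-sphere. Restriction to a spanning subset of $E$ induces a homotopy equivalence of these spheres. For a nonzero sign vector $s$, the poset of covectors $Y\ge s$ is empty or contractible. These are standard consequences of the topological representation theorem \cite[Chapters 4 and 5]{BLSWZ}.
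\item[(O2)] Let $T_-\neq T_+$ be topes, and order the topes by inclusion of the sets on which they differ from $T_-$. The open interval $(T_-,T_+)$ is contractible unless the sign vector that equals $T_-$ where the two topes agree, and is $0$ elsewhere, is a covector. This is due to Edelman and Walker \cite{EW}, \cite[Theorem 4.4.2]{BLSWZ}.
\end{enumerate}

A rank $k$ \df{matroid bundle} over a poset $\PP$ is an order preserving map $b\mapsto\M(b)$ to the rank $k$ oriented matroids on a fixed finite set $E$. Let
\[
\mathcal{E}=\{(b,Y): b\in\PP,\ Y\in\csph(\M(b))\}
\]
with the product order. Anderson and Davis proved that $\|\mathcal{E}\|\to\|\PP\|$ is a quasifibration \cite{AD}. The associated fibration $\xi$, whose fibers are homotopy $(k-1)$-spheres, is the \df{spherical fibration} of the matroid bundle.

\subsection{Combinatorial differential manifolds}

For a simplex $\Delta$, let $\st\Delta$ be its closed star and $\lk\Delta$ its link. Let $\partial\st\Delta$ consist of the simplices of $\st\Delta$ that do not contain $\Delta$. We identify simplices with their vertex sets when convenient. An element $e$ is in the \df{convex hull} of a set $I$ when some circuit has negative part $\{e\}$ and positive part in $I$. We use MacPherson's axioms \cite{Mac,AndCD} in the following form.

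\begin{definition}
\label{defCD}
A \df{CD manifold} of dimension $n$ consists of a triangulated closed $n$-manifold $X$, a regular cell complex subdividing $X$, and a rank $n$ oriented matroid $\M_\sigma$ for each cell $\sigma$. The elements of $\M_\sigma$ are the vertices of $\st\Delta(\sigma)$, where $\Delta(\sigma)$ is the smallest simplex containing $\sigma$. We require the following.
\begin{enumerate}
\item[(CD1)] $\Delta(\sigma)$ is a positive circuit of $\M_\sigma$, which is a loop if $\Delta(\sigma)$ is a vertex.
\item[(CD2)] Each simplex of $\partial\st\Delta(\sigma)$ is independent in $\M_\sigma$, and no other nonloop is in its convex hull.
\item[(CD3)] If $\sigma$ is a face of $\rho$, then the restriction of $\M_\sigma$ to $\st\Delta(\rho)$ is below $\M_\rho$ in the weak order.
\end{enumerate}
\end{definition}

The model for $\M_\sigma$ is the configuration of vectors from a point of $\sigma$ to the vertices of a flattened star.

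Let $\PP$ be the set of pairs of cells $b=(\sigma,\rho)$ with $\sigma\le\rho$. Set $(\sigma,\rho)\le(\sigma',\rho')$ when $\sigma\le\sigma'\le\rho'\le\rho$. Let $\M(b)$ be the restriction of $\M_\sigma$ to $\st\Delta(\rho)$, with all other vertices of $X$ added as loops. It has rank $n$ by (CD2), and it is order preserving in $b$ by (CD3). This is the \df{tangent matroid bundle}.

We identify $\|\PP\|$ with $X$ by sending $(\sigma,\rho)$ to the midpoint of the barycenters of $\sigma$ and $\rho$. This is the interval subdivision of \cite{Wal}.

By Kister's theorem \cite{Kis}, each neighborhood of the diagonal in $X\times X$ contains an open neighborhood that is an $\R^n$-bundle under the first projection. Removing the diagonal from it gives the \df{tangent spherical fibration} of $X$.

\section{Tools}
\label{secTools}

\subsection{Open families}

For $U\subseteq Z\times W$ and $z\in Z$, let $U_z$ be the fiber of $U$ over $z$.

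\begin{lemma}
\label{lemOpen}
Let $Z,W,W'$ be metrizable, let $U\subseteq Z\times W$ and $U'\subseteq Z\times W'$ be open, and let $\varphi:U\to U'$ be a map over $Z$. If each $U_z\to U'_z$ is a weak equivalence, then so is $\varphi$.
\end{lemma}

\begin{proof}
Let $R$ be the space of pairs $(u,\gamma)$, where $u\in U_z$ for some $z$ and $\gamma$ is a path in $U'_z$ starting at $\varphi(u)$. Then $R$ deformation retracts to $U$, and the endpoint map $R\to U'$ has weakly contractible fibers. By a lemma of Weiss \cite[Lemma 2.2]{Wei}, it suffices to show that this map is a Serre microfibration. That is, we must lift homotopies of compact families for a short time.

Take a compact family of points $((z_0,w),\gamma)$ in $R$, and of paths $(z_t,w'_t)$ in $U'$ that start at their endpoints. For small $t$ we have $(z_t,w)\in U$; write $\varphi(z_t,w)=(z_t,v_t)$. Follow $v_s$ as $s$ goes from $t$ to $0$, then $\gamma$, and then $w'_s$ as $s$ goes from $0$ to $t$. Give the three pieces durations proportional to $t,1,t$. Since $U'$ is open and the family is compact, this path lies in $U'_{z_t}$ for all $t$ below a uniform positive bound. This is the required lift.
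\end{proof}

\subsection{Increasing families}
\label{subsecIncreasing}

Let $C_b$ be compact semialgebraic sets that increase with $b$ in a finite poset $\PP$. Their \df{total space} is
\[
\bigcup_c\ \|c\|\times C_{\min c},
\]
where $c$ ranges over the chains of $\PP$. This is the homotopy colimit of the family. If all inclusions $C_b\subseteq C_{b'}$ are homotopy equivalences, then the projection to $\|\PP\|$ is a quasifibration \cite[Section 1]{Qui}.

For a closed cone $C$, let $\Sp C$ be its intersection with the unit sphere. Then $\Sp C\simeq C\setminus 0$.

\section{Smooth resolutions}
\label{secMain}

\begin{proof}[Proof of Theorem \ref{thmMain}]
By Theorems \ref{thmTangent} and \ref{thmThom}, the tangent spherical fibration of $X$ has a Thom class in $\MSO$. A closed manifold with this property has a fundamental class in $\MSO_n(X)$, and cap product with that class is an isomorphism \cite[Section V.2]{Rud}. The fundamental class is represented by a map from a closed oriented smooth manifold. It maps to a generator of the top homology of each component of $X$, so the map has degree one for a suitable choice of orientations.
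\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPL}]
We use mod 3 cohomology and the Milnor operations $Q_i$, which have odd degree $2\cdot3^i-1$. The mod 3 cohomology of $\MSO$ lies in even degrees. So if a spherical fibration has a Thom class in $\MSO$, then its mod 3 Thom class $U$ satisfies $Q_2U=0$. By Theorems \ref{thmTangent} and \ref{thmThom}, this applies to the tangent spherical fibration of every oriented CD manifold. The stable tangent spherical fibration of a closed manifold is a homotopy invariant \cite{Spi}. It therefore suffices to find a closed oriented PL manifold with $Q_2U\neq0$, since products with spheres then give all larger dimensions.

Tsuchiya proved that the annihilator of the universal oriented PL Thom class in the Steenrod algebra is the left ideal generated by $Q_0$ and $Q_1$ \cite{Tsu}. Hence, some oriented PL $\R^m$-bundle $\eta$ over a finite complex $Z$ has $Q_2U\ne0$. Embed $Z$ in a Euclidean space and extend $\eta$ over an open regular neighborhood. The total space is an oriented PL manifold whose tangent bundle over $Z$ is stably $\eta$. Choose a compact codimension 0 submanifold with $Z$ in its interior, and take its double. The class $Q_2U$ of this closed manifold is nonzero, because its restriction over $Z$ is nonzero.
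\end{proof}

\section{The complex cone}
\label{secCone}

\begin{definition}
For an oriented matroid $\M$ on $E$, let
\begin{align*}
A(\M)&=\{x\in\R^E:\sign(x)\le Y\text{ for some covector }Y\text{ of }\M\},\\
K(\M)&=\{x+iy\in\C^E: ax+by\in A(\M)\text{ for all }a,b\in\R\}.
\end{align*}
\end{definition}

Both sets are closed semialgebraic cones, and both increase with $\M$ in the weak order. Both are preserved when individual coordinates are multiplied by nonnegative numbers. Setting the $e$-coordinate to zero gives the cones of $\M\setminus e$. Also, $A(\M)=-A(\M)$, and $K(\M)$ is invariant under complex scalars. If $B$ is a basis, then $\R^B\subseteq A(\M)$ and $\C^B\subseteq K(\M)$.

\begin{lemma}[Cones]
\label{lemCone}
For each basis $B$ of $\M$, the inclusions $\Sp\R^B\subseteq\Sp A(\M)$ and $\Sp\C^B\subseteq\Sp K(\M)$ are homotopy equivalences.
\end{lemma}

\subsection{From cones to Thom classes}

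Fix a rank $k$ matroid bundle over a finite poset $\PP$, with spherical fibration $\xi$. Let $Z=\|\PP\|$, which we may assume is connected.

If $b\le b'$, then a basis of $\M(b)$ is a basis of $\M(b')$. By Lemma \ref{lemCone}, all inclusions in each of the families $\Sp A(\M(b))$ and $\Sp K(\M(b))$ are homotopy equivalences. Their total spaces are therefore spherical quasifibrations over $Z$.

\begin{claim}
\label{claimModels}
These quasifibrations are equivalent to $\xi$ and $\xi\oplus\xi$ respectively.
\end{claim}

\begin{proof}
The space $\Sp A(\M(b))$ is a simplicial complex whose faces are the nonzero sign vectors $s$ that lie below a covector. By Thomason's theorem \cite{Tho}, the first total space is equivalent over $Z$ to the order complex of the poset of all such pairs $(b,s)$. This poset contains $\mathcal{E}$. The inclusion is a homotopy equivalence on the fiber over each $b$, by (O1) and Quillen's fiber lemma. This identifies the first quasifibration with $\xi$.

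The family $\Sp(A\times A)=\Sp A*\Sp A$ then gives $\xi\oplus\xi$. The inclusion $\Sp K\subseteq\Sp(A\times A)$ is a homotopy equivalence, since both spaces contain $\Sp\C^B$ as a homotopy equivalent subspace.
\end{proof}

\begin{claim}
\label{claimMU}
$\xi\oplus\xi$ has a Thom class in $\MU$.
\end{claim}

\begin{proof}
Let $P\subseteq P^+$ be the total spaces of the projectivizations of the cones $K(\M(b))$ and $K(\M(b))\times\C$. By Claim \ref{claimModels}, $P^+/P$ is the Thom space of $\xi\oplus\xi$. The circle acts freely on the unit spheres of these cones. So Lemma \ref{lemCone} shows that $(P^+,P)$ is a quasifibration pair over $Z$, with fibers equivalent to $(\C\mathrm{P}^k,\C\mathrm{P}^{k-1})$.

Let $x\in\MU^2(P^+)$ be pulled back from the complex orientation of the projective space of $\C^E\times\C$. By the Leray--Hirsch theorem, $1,x,\dots,x^{k-1}$ is a basis of $\MU^*(P)$ over $\MU^*(Z)$. Write $x^k=\sum_{j<k}a_jx^j$ on $P$. Each $a_j$ restricts to zero at a point of $Z$, because $x^k=0$ on $\C\mathrm{P}^{k-1}$.

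The class $x^k-\sum a_jx^j$ on $P^+$ vanishes on $P$, so it lifts to $\MU^{2k}(P^+,P)$. On each fiber the lift is the generator of $\MU^{2k}(\C\mathrm{P}^k,\C\mathrm{P}^{k-1})$ that maps to $x^k$. Thus it is a Thom class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmThom}]
Consider the Atiyah--Hirzebruch spectral sequences for the $\MSO$-cohomology of $Z$ and of the Thom spaces of $\xi$ and $\xi\oplus\xi$. The integral Thom class $U$ of $\xi$ lies on the second page, and we must show that it is a permanent cycle. Its product with itself, $U^2$, is the integral Thom class of $\xi\oplus\xi$. By Claim \ref{claimMU}, $U^2$ is a permanent cycle.

Suppose $U$ survives to page $r$. Then multiplication by $U$ and by $U^2$ identifies the $r$th page for $Z$ with the $r$th pages for the two Thom spaces. Write $d_rU=aU$, where $a$ has total degree 1. The Leibniz rule gives
\[
0=d_r(U^2)=aU\cdot U+(-1)^kU\cdot aU=2aU^2,
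\]
so $2a=0$.

On the other hand, $\MSO$ localized at 2 is a wedge of Eilenberg--MacLane spectra \cite[Section IV.6]{Rud}. All differentials therefore vanish after localizing at 2, and $a$ has odd order. Thus $a=0$. Since $Z$ is finite dimensional, $U$ is a permanent cycle.
\end{proof}

\subsection{Deleting an element}

We prove Lemma \ref{lemCone} by deleting the elements outside $B$ one at a time. Each deletion uses the following lemma, in which we regard a sign vector as a vector with entries $0,\pm1$.

\begin{lemma}[Lines]
\label{lemLine}
Let $\M$ have ground set $F\sqcup G$, and let $s\in\{+,-\}^F$ be such that $(s,0)$ is not a covector. Let $y\in\R^G$ satisfy $(s,y),(s,-y)\in A(\M)$. Then $\Sp P$ is contractible, where
\[
P=\{x\in\R^G:(s,x+ty)\in A(\M)\text{ for all }t\in\R\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemCone}]
The cones of the restriction of $\M$ to $B$ are $\R^B$ and $\C^B$. So it suffices to show that deleting an element $e$ that is not a coloop changes neither homotopy type. If $e$ is a loop, the cones do not change. Assume that it is not a loop, and write the $e$-coordinate first.

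The sign vector $(+,0)$ is not a covector, since $e$ is not a coloop. For $y$ with $(1,\pm y)\in A(\M)$, let $P(y)$ be the cone of Lemma \ref{lemLine} with $F=\{e\}$ and $s=+$. Each $\Sp P(y)$ is contractible, and $y=0$ is allowed because $e$ is not a loop.

The space $\Sp A(\M)$ is obtained from $\Sp A(\M\setminus e)$ by attaching cones along $\Sp P(0)$ and $-\Sp P(0)$. This proves the real case.

For the complex case, let
\[
L=\{z:(1,z)\in K(\M)\}=\{x+iy:(1,x+ty)\in A(\M)\text{ for all }t\in\R\}.
\]
By invariance under unit complex scalars, $\Sp K(\M)$ is obtained from $\Sp K(\M\setminus e)$ by attaching $S^1\times\operatorname{cone}(\Sp L)$ along $S^1\times\Sp L$. It remains to show that $\Sp L$ is contractible.

The cone $L$ is preserved when $x$ and $y$ are scaled independently by nonnegative numbers. Hence, $\Sp L$ is the double mapping cylinder of the projections $L_1\leftarrow L_{12}\to L_2$, where
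\begin{align*}
L_1&=\Sp P(0),\\
L_2&=\{y:|y|=1,\ (1,\pm y)\in A(\M)\},\\
L_{12}&=\{(x,y):y\in L_2,\ x\in\Sp P(y)\}.
\end{align*}
The map $L_{12}\to L_2$ is a semialgebraic map of compact sets with contractible fibers. It is a homotopy equivalence by Smale's Vietoris theorem \cite{Sma}. Therefore $\Sp L\simeq L_1$, which is contractible.
\end{proof}

\subsection{Lines in the real cone}

\begin{proof}[Proof of Lemma \ref{lemLine}]
We induct on the number of zero coordinates of $y$, for all $\M$ at once.

Suppose $y$ has no zero coordinate. Then $T_\pm=(s,\pm\sign y)$ are topes. They are distinct, since otherwise $G=\emptyset$ and $(s,0)$ would be a covector. The $g$-coordinate of $x+ty$ changes sign at time $u_g=-x_g/y_g$. Since $A(\M)$ is closed, $x\in P$ if and only if, for each $t$, reversing $T_-$ on $\{g:u_g<t\}$ gives a tope.

Each $u\in\R^G$ has a unique expression
\[
u=c\,\mathbf{1}_G-\sum_j a_j\mathbf{1}_{G_j}
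\]
with $a_j>0$ and a chain $G_1\subsetneq\dots\subsetneq G_l$ of nonempty proper subsets of $G$. The $G_j$ are the nonempty proper sets of the form $\{g:u_g<t\}$. This identifies $P$ with the product of $\R$ and the open cone on the order complex of $(T_-,T_+)$. So $\Sp P$ is the suspension of that order complex, which is contractible by (O2).

Now suppose $y_g=0$. Write vectors in $\R^G$ as $(x_g,x')$, and let
\[
P_\epsilon=\{x':(s,\epsilon,x'+ty')\in A(\M)\text{ for all }t\},\qquad \epsilon\in\{0,+,-\}.
\]
Then $P_\pm\subseteq P_0$. Call $\epsilon\in\{+,-\}$ \df{admissible} when $(s,\epsilon,\pm y')\in A(\M)$. Letting $t\to\pm\infty$ shows that $P_\epsilon$ is empty unless $\epsilon$ is admissible. So $\Sp P$ is obtained from $\Sp P_0$ by attaching a cone along $\Sp P_\epsilon$ for each admissible $\epsilon$. By induction, applied with $F\cup\{g\}$, the space $\Sp P_\epsilon$ is contractible whenever $\epsilon$ is admissible and $(s,\epsilon,0)$ is not a covector.

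If neither $(s,+,0)$ nor $(s,-,0)$ is a covector, then $(s,0)$ is not a covector of $\M\setminus g$. By induction $\Sp P_0$ is contractible, and so is $\Sp P$.

Otherwise, $Y=(s,\epsilon,0)$ is a covector for some $\epsilon\in\{+,-\}$. Then $(s,-\epsilon,0)$ is not a covector, since eliminating $g$ would contradict our hypothesis. Composing covectors with $Y$ on the left shows that $(s,0,w)\in A(\M)$ implies $(s,\epsilon,w)\in A(\M)$. Hence, $\epsilon$ is admissible and $P_\epsilon=P_0$. Attaching the cone for $\epsilon$ therefore gives a contractible space. The cone for $-\epsilon$, if present, is attached along a contractible subspace.
\end{proof}

\section{The tangent fibration}
\label{secTangent}

Fix a CD manifold $X$ of dimension $n\ge1$, which we may assume is connected. Consider a cell $\sigma$ and a simplex $\Delta\supseteq\Delta(\sigma)$. Let $\N(\sigma,\Delta)$ be the restriction of $\M_\sigma/\Delta$ to the vertices of $\lk\Delta$.

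Removing one vertex of $\Delta(\sigma)$ from $\Delta$ leaves a basis of the span of $\Delta$, by (CD1) and (CD2). So $\N(\sigma,\Delta)$ has rank $n-\dim\Delta$, and the simplices of $\lk\Delta$ are independent in it. We write $L[W]$ for the subcomplex of a complex $L$ induced on the vertices in $W$.

\begin{lemma}[Halves of links]
\label{lemHalf}
Let $L=\lk\Delta$ be nonempty and let $Y\in\csph(\N(\sigma,\Delta))$. Then $L[W]$ is contractible whenever $Y^+\subseteq W\subseteq Y^+\cup Y^0$. Also, $L$ is homotopy equivalent to a sphere of dimension $\dim L$.
\end{lemma}

\subsection{From halves to directions}

For $b=(\sigma,\rho)\in\PP$, let $D(b)$ be the open star of $\Delta(\rho)$. These sets increase with $b$. For $\beta\in\|\PP\|=X$, let $D(\beta)=D(b)$, where $b$ is the largest vertex of the open simplex containing $\beta$. Then $\{(\beta,p):p\in D(\beta)\}$ is open in $X\times X$. It contains the diagonal: if $(\sigma_0,\rho_0)$ is the smallest vertex of that simplex, then $\beta$ is in the open cell $\rho_0$, and $\Delta(\rho_0)\supseteq\Delta(\rho)$.

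Let $\Conf(D)$ be the space of ordered pairs of distinct points of $D$, and set
\[
\mathcal{F}=\{(\beta,p,q):(p,q)\in\Conf(D(\beta))\}.
\]

\begin{claim}
\label{claimConf}
There is a map over $X$ from the tangent spherical fibration to $\mathcal{F}$ that is a weak equivalence, both on total spaces and on each fiber.
\end{claim}

\begin{proof}
Let $D$ be the open star of a simplex $\Delta$, which is a contractible manifold. For $p$ interior to $\Delta$, we have $D\setminus p\simeq\partial\Delta*\lk\Delta\simeq S^{n-1}$ by Lemma \ref{lemHalf}. The same holds for every $p\in D$ by homogeneity.

If $O\subseteq D$ is a neighborhood of $p$ homeomorphic to $\R^n$, then $O\setminus p\to D\setminus p$ is a homology isomorphism by excision. It is a map of homotopy spheres, so it is a homotopy equivalence. The first projection $\Conf(D)\to D$ is a fiber bundle over a contractible base, with fiber $D\setminus p$. Consequently,
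\begin{equation}
\label{eqConf}
O\setminus p\ \longrightarrow\ \Conf(O)\ \longrightarrow\ \Conf(D)
\end{equation}
are homotopy equivalences.

Choose the Kister neighborhood of the diagonal inside $\{(\beta,q):q\in D(\beta)\}$, and send $(\beta,q)$ to $(\beta,\beta,q)$. This is an equivalence on fibers by \eqref{eqConf}, and Lemma \ref{lemOpen} finishes the proof.
\end{proof}

Now consider a point $\varepsilon=\sum_it_i(b_i,Y_i)$ of $\|\mathcal{E}\|$, where all $t_i>0$ and $(b_m,Y_m)$ is the largest vertex. Let $f_\varepsilon:X\to\R$ be linear on simplices, with values $\sum_it_iY_i$ at the vertices. It depends continuously on $\varepsilon$, and its sign vector on the vertices is $Y_m$. Put $D(\varepsilon)=D(b_m)$, and define
\[
\mathcal{I}=\{(\varepsilon,p,q):p,q\in D(\varepsilon),\ f_\varepsilon(p)<f_\varepsilon(q)\}.
\]
This is open in $\|\mathcal{E}\|\times X\times X$, and it has evident maps over $X$ to both $\|\mathcal{E}\|$ and $\mathcal{F}$.

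\begin{claim}
\label{claimFibers}
The fibers of $\mathcal{I}\to\|\mathcal{E}\|$ are contractible.
\end{claim}

\begin{proof}
Write $f=f_\varepsilon$, $Y=Y_m$, $b_m=(\sigma,\rho)$, $\Delta=\Delta(\rho)$, and $D=D(\varepsilon)$. The fiber is
\[
H=\{(p,q)\in D\times D:f(p)<f(q)\}.
\]
A segment from a point of $D$ to an interior point of $\Delta$ stays in $D$, and $f$ is linear on it.

If $f$ is not constant on $\Delta$, choose interior points $p_0,q_0$ of $\Delta$ with $f(p_0)<f(q_0)$. The straight line homotopy contracts $H$ to $(p_0,q_0)$.

Suppose $f$ is constant on $\Delta$. Since $Y$ is orthogonal to the positive circuit $\Delta(\sigma)\subseteq\Delta$, the constant is $0$. So $Y$ is a nonzero covector of $\N(\sigma,\Delta)$. Let $D^+$ and $D^-$ be the subsets of $D$ where $f$ is positive and negative. They are homotopy equivalent to $L[Y^+]$ and $L[Y^-]$, where $L=\lk\Delta$. Both are contractible by Lemma \ref{lemHalf}.

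Cover $H$ by the open sets $H_1=\{f(q)>0\}$ and $H_2=\{f(p)<0\}$. Moving $p$ straight to an interior point of $\Delta$ shows that $H_1\simeq D^+$, and likewise $H_2\simeq D^-$. Their intersection is $D^-\times D^+$. All three sets are contractible, so $H$ is contractible.
\end{proof}

\begin{claim}
\label{claimDegree}
For each vertex $b\in\PP$, the map of fibers $\mathcal{I}_b\to\mathcal{F}_b=\Conf(D(b))$ is a weak equivalence.
\end{claim}

\begin{proof}
Let $b=(\sigma,\rho)$ and $\Sigma=\|\csph(\M(b))\|$. Choose an $n$-simplex $\tau\supseteq\Delta(\rho)$, with interior $O$. The set $\tau$ spans $\M(b)$, and its only circuit is the positive circuit $\Delta(\sigma)$. So the covectors of the restriction to $\tau$ are the sign vectors of the hyperplane
\[
V=\Big\{w\in\R^\tau:\sum_{v\in\Delta(\sigma)}w_v=0\Big\}.
\]
No nonzero covector has the sign vector of a constant function.

Let $\mathcal{J}\subseteq\mathcal{I}_b$ be the subset where $p,q\in O$. The fibers of $\mathcal{J}\to\Sigma$ are nonempty and convex. By Lemma \ref{lemOpen} and Claim \ref{claimFibers}, both $\mathcal{J}$ and $\mathcal{I}_b$ map to $\Sigma$ by weak equivalences. In view of \eqref{eqConf}, it suffices to show that
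\[
\mathcal{J}\to V_0\setminus0,\qquad(\varepsilon,p,q)\mapsto q-p,
\]
is a weak equivalence. Here we use barycentric coordinates, and $V_0\subset\R^\tau$ is the hyperplane of vectors with sum zero.

Let $g(\varepsilon)$ be the orthogonal projection to $V_0$ of the vector of values of $f_\varepsilon$ on $\tau$. The inner product of $g(\varepsilon)$ and $q-p$ is positive on $\mathcal{J}$, so the two maps are homotopic in $V_0\setminus0$. We are left with showing that $g:\Sigma\to V_0\setminus0$ is a homotopy equivalence.

The map $g$ factors through the covector sphere $\Sigma_\tau$ of the restriction to $\tau$, and $\Sigma\to\Sigma_\tau$ is an equivalence by (O1). For each vertex of $\Sigma_\tau$, choose a point of $V$ with that sign vector, and extend linearly. This gives a homotopy equivalence $\Sigma_\tau\to V\setminus0$. The straight line homotopy from this map to the one defined by $f_\varepsilon$ preserves sign vectors, so it avoids the constant functions. Finally, orthogonal projection $V\to V_0$ is an isomorphism.
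\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTangent}]
By Claim \ref{claimFibers} and Lemma \ref{lemOpen}, $\mathcal{I}\to\|\mathcal{E}\|$ is a weak equivalence, and so is its restriction over a vertex $b$. Since $\|\mathcal{E}\|\to X$ is a quasifibration, $\mathcal{I}_b$ maps by a weak equivalence to the homotopy fiber of $\mathcal{I}\to X$. The same holds for $\mathcal{F}_b$ by Claim \ref{claimConf}.

By Claim \ref{claimDegree}, $\mathcal{I}\to\mathcal{F}$ is then an equivalence on homotopy fibers. Thus the maps
\[
\|\mathcal{E}\|\longleftarrow\mathcal{I}\longrightarrow\mathcal{F}
\]
and the map of Claim \ref{claimConf} give a chain of weak equivalences over $X$ from $\xi$ to the tangent spherical fibration. The classes in \cite{AD} are defined from the Thom class of $\xi$, so the last assertion follows.
\end{proof}

\subsection{Halves of links}

It remains to prove Lemma \ref{lemHalf}. Let $\N=\N(\sigma,\Delta)$ and $r=n-\dim\Delta$. Since $X$ is a manifold, $L$ is a closed homology manifold with the homology of $S^{r-1}$. We induct on $r$, starting with the two realizable cases.

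\begin{claim}
\label{claimLow}
If $r=1$, then the two vertices of $L$ have opposite signs in $\N$. If $r=2$, then the cycle $L$ winds monotonically once around the origin in any realization of $\N$.
\end{claim}

\begin{proof}
Choose a cell $\rho\ge\sigma$ with $\Delta(\rho)=\Delta$, and let $\N'=\N(\rho,\Delta)$. Then $\N\le\N'$ by (CD3).

We first show that no vertex $v$ of $L$ is in the convex hull, in $\N'$, of a simplex $\tau\not\ni v$ of $L$. The restriction of $\M_\rho$ to $\Delta\cup\tau\cup\{v\}$ has corank at most 2, so we may realize it. If $v$ were in that convex hull, it would be a nonnegative combination of $\tau$ plus a vector in the span of $\Delta$. By (CD1), the latter vector is a nonnegative combination of a proper face $F$ of $\Delta$. Then $v$ would be in the convex hull of $F\cup\tau$ in $\M_\rho$, contrary to (CD2).

For $r=1$, this says that the two vertices have opposite signs in $\N'$. They are nonloops of $\N\le\N'$, so the same is true in $\N$.

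For $r=2$, apply the previous case to each simplex $\Delta\cup\{v\}$. It shows that the cycle turns monotonically, through an angle less than $\pi$ along each edge, in realizations of both $\N$ and $\N'$. By the non-overlap just proved, it winds once for $\N'$. If it winds $w$ times for $\N$, then a nonzero covector of $\N$ changes sign $2w$ times around the cycle. That covector is below a covector of $\N'$, which changes sign only twice. Thus $w=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemHalf}]
For $r\le2$, Claim \ref{claimLow} shows that $L[W]$ is a point or an arc. Assume $r\ge3$, and let $d=r-1$.

Starting with $L[Y^+]$, add the vertices of $W\setminus Y^+$ one at a time. Adding $v$ to the current set $W'$ attaches a cone along $\lk(\Delta\cup\{v\})[W']$. Since $Y(v)=0$, the covector $Y$ restricts to a covector of $\N(\sigma,\Delta\cup\{v\})$. This restriction is nonzero because the link of $v$ in $L$ spans $\N/v$. So the cone is attached along a contractible complex, by induction.

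Hence, $L[Y^+]\subseteq L[W]$ is a homotopy equivalence. In particular, $L[Y_1^+]\subseteq L[Y_2^+]$ is a homotopy equivalence for all nonzero covectors $Y_1\le Y_2$.

Let $R$ be the poset of pairs $(Y,\tau)$, where $Y\in\csph(\N)$ and $\tau$ is a nonempty simplex of $L[Y^+]$. We consider its two projections.

The preimage of the simplices containing $\tau$ retracts to the poset of covectors that are positive on $\tau$. This poset is nonempty since $\tau$ is independent, and so it is contractible by (O1). Quillen's Theorem A gives $\|R\|\simeq L$.

The preimage of the covectors below $Y$ retracts to $L[Y^+]$. By the equivalences above and Quillen's Theorem B \cite{Qui}, we obtain a homotopy fiber sequence
\[
F\longrightarrow L\longrightarrow S^d,\qquad F=L[Y^+].
\]

We finish with a dimension count of the kind used for fibrations of Poincar\'e complexes \cite{Got}. Since $L$ is connected and $d\ge2$, the finite complex $F$ is connected and $\pi_1F\to\pi_1L$ is onto. Let $\widetilde L$ be the universal cover of $L$, and let $\widetilde F$ be the induced connected cover of $F$. Then $\widetilde F\to\widetilde L\to S^d$ is again a homotopy fiber sequence.

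Let $q$ be the top degree in which $\widetilde F$ has nonzero homology. The Serre spectral sequence gives $H_{q+d}(\widetilde L)\cong H_q(\widetilde F)\neq0$. Since $\widetilde L$ has dimension $d$, we have $q=0$. Also, $\pi_1\widetilde F$ is a quotient of $\pi_2S^d$, so it is abelian and therefore trivial. Thus $\widetilde F$ is contractible, and $\widetilde L\simeq S^d$.

A connected polyhedral homology $d$-manifold with nonzero $H_d$ is compact, so $\pi_1L$ is finite. Now $F$ is a finite dimensional aspherical complex with finite fundamental group, so it is contractible. Hence, $L[W]$ is contractible and $L\simeq S^d$.
\end{proof}

\end{document}
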